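\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\alph*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
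\newcommand{\cV}{\mathcal V}
\newcommand{\iw}{\mathsf a}
\newcommand{\hmax}{h_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Entropy at infinity on arithmetic quotients]{Entropy at infinity and large deviations\\ on arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A17, 37A35, 22E40, 11J83, 60F10}

\begin{abstract}
We compute the entropy at infinity of every diagonal flow on every non-compact irreducible arithmetic quotient $G/\Gamma$. It is the maximal entropy minus an explicit constant $\kappa$, determined by the maximal rational parabolic subgroups. The same constant is the large deviation rate for the time that a random orbit spends near infinity. It also gives the sharp semicontinuity inequality for entropy under escape of mass, and the dimension of the set of points that diverge on average. As an application, the symmetric $g\times g$ matrices that are singular on average have Hausdorff dimension $g^2/2$.
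\end{abstract}

\maketitle

\section{Introduction}

A sequence of invariant probability measures on a non-compact space can lose mass in the limit, and the lost mass can take entropy with it. For a flow $(a_t)$ on a locally compact space, the amount is measured by the \emph{entropy at infinity}, or entropy in the cusp,
\[
h_\infty=\sup_{(\mu_n)_n\to0}\ \limsup_{n\to\infty}h(\mu_n).
\]
Here $h(\mu)$ is the entropy of the time one map, and the supremum is over sequences of invariant probability measures that tend vaguely to zero. Finding $h_\infty$ for diagonal flows on finite volume homogeneous spaces is a basic problem in homogeneous dynamics. The answer tells us how much entropy is needed to rule out escape of mass in an equidistribution argument, and it is closely tied to the dimension of sets of singular matrices.

The first case was treated by Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{elmv} in their proof of Duke's theorem. On the modular surface, at most half of the maximal entropy can escape. The same bound holds on Hilbert modular spaces \cite{ka2}, and it is the exact value in real rank one \cite{ekp,kp}. In higher rank the proportion depends on the flow. On $\SL_n(\R)/\SL_n(\Z)$, flows with two eigenvalues were studied in \cite{ek,ka1,kklm}, alongside the computation of the dimension of singular vectors and matrices \cite{ch,cc,dfsu}. For arbitrary diagonal flows on that space, Mor \cite{mo} bounded the entropy in the cusp by contributions of parabolic subgroups, and Solan \cite{so} computed the dimension of the divergent trajectories in a metric adapted to the flow. Products are considered in \cite{agms}. On a general quotient, Guan and Shi \cite{gs} and Rodriguez Hertz and Wang \cite{rw} proved that the escaping trajectories have less than full dimension, without identifying the gap. As far as we know, the value of $h_\infty$ has remained unknown outside these families. The Siegel modular groups are an example.

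In this article we determine $h_\infty$ for all diagonal flows on all irreducible arithmetic quotients.

Our point of view comes from the work of Iommi, Jordan and Velozo \cite{ijv} on suspension flows over countable Markov shifts. They treat escape of mass as a large deviation event. They estimate the measure of the orbit segments that begin and end in a fixed part of the space but rarely visit a larger one. The rate is a Legendre transform of a pressure at infinity, and a variational principle ties it to compactly supported ergodic measures whose mass escapes. We follow this scheme, although no symbolic model is used here. The role of the pressure at infinity is played by the growth rate of a spherical function.

To state the results, let $\mathbf G$ be a simply connected, almost $\Q$-simple, $\Q$-isotropic algebraic group. Let $G=\mathbf G(\R)$, let $\Gamma\subset\mathbf G(\Q)$ be an arithmetic subgroup, and let $m$ be the Haar probability measure on $X=G/\Gamma$. Let $\fa$ be a maximal $\R$-split abelian subalgebra of the Lie algebra $\fg$, with Weyl group $W$ and half sum of positive roots $\rho$. These are chosen compatibly with a minimal rational parabolic subgroup, as in Section~\ref{sec:arith}. After a conjugation, every non-trivial $\R$-diagonalizable one-parameter subgroup is $a_t=\exp(tH)$ with $H\in\fa$ dominant and non-zero. The maximal entropy is $\hmax=h(m)=2\ip\rho H$.

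The standard maximal rational parabolic subgroups $P_\alpha$ are indexed by the set $\Delta$ of simple rational roots. Let $\chi_\alpha$ be the sum of the roots in the unipotent radical of $P_\alpha$. Define
\begin{equation}\label{eq:kappa}
p(\Lambda)=\max_{w\in W}\ip{w(\rho-\Lambda)}H-\ip\rho H,\qquad
\kappa_\alpha=-\min_{s\in\R}p(s\chi_\alpha),\qquad
\kappa=\min_{\alpha\in\Delta}\kappa_\alpha .
\end{equation}
We will see that $0<\kappa\le\hmax/2$. For a compact set $D\subset X$ and $\delta\in(0,1]$, put
\[
R_T(D,\delta)=\big\{x\in X:\Leb\{t\in[0,T]:a_tx\notin D\}\ge\delta T\big\}.
\]

\begin{theorem}\label{thm:main}
In the setting above, the following hold.
\begin{enumerate}
\item We have $h_\infty=\hmax-\kappa$. The supremum is attained along a sequence of ergodic measures with compact support.
\item If invariant probability measures $\mu_n$ converge vaguely to $\nu$, then
\[
\limsup_{n\to\infty}h(\mu_n)\le \nu(X)\,h\Big(\frac{\nu}{\nu(X)}\Big)+(1-\nu(X))(\hmax-\kappa),
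\]
where the first term is zero if $\nu=0$. For every invariant $\nu$ of mass at most one, some sequence gives equality.
\item Let $\delta\in(0,1]$ and $\eps>0$. For every sufficiently large compact set $D$,
\[
-\delta\kappa\le\liminf_{T\to\infty}\frac1T\log m(R_T(D,\delta))\le\limsup_{T\to\infty}\frac1T\log m(R_T(D,\delta))\le-\delta\kappa+\eps .
\]
\end{enumerate}
\end{theorem}

Finite covers do not change $h_\infty$. Hence, by the Margulis arithmeticity theorem and the rank one results quoted above, part (a) determines $h_\infty$ for every irreducible non-uniform lattice in a connected semisimple Lie group with finite centre and no compact factors.

\begin{corollary}\label{cor:mass}
\begin{enumerate}
\item If $h(\mu_n)\ge c$ for all $n$, then every vague limit of $(\mu_n)_n$ has mass at least $1-(\hmax-c)/\kappa$. This is sharp for every $c\in[\hmax-\kappa,\hmax]$.
\item Let $\phi$ be continuous and vanish at infinity. If $\sup_\mu\big(h(\mu)+\int\phi\,d\mu\big)>\hmax-\kappa$, then the supremum is attained.
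\end{enumerate}
\end{corollary}

The hypothesis in (b) is the analogue of strong positive recurrence in \cite{ijv}.

A point $x$ \emph{diverges on average} if $\Leb\{t\in[0,T]:a_tx\in D\}=o(T)$ for every compact set $D$. Let $U$ be the unstable horospherical subgroup of $(a_t)$ and $B_1^U$ its unit ball. A \emph{box of order $t$} is a set $a_{-t}B^U_1a_t\,u$ with $u\in U$. Let $\dim_a$ be the Hausdorff dimension on $U$ defined with covers by boxes, a box of order $t$ having size $e^{-t}$.

\begin{theorem}\label{thm:dim}
For every $x\in X$,
\[
\dim_a\{u\in U: ux\text{ diverges on average}\}=\hmax-\kappa .
\]
If $\ad H$ has only one positive eigenvalue $\vartheta$, then the usual Hausdorff dimension of this set is $(\hmax-\kappa)/\vartheta$.
\end{theorem}

For trajectories that diverge outright, this gives only an upper bound.

There are two main difficulties. First, in higher rank the cusps overlap, so an orbit can stay far out while it passes from one rational parabolic subgroup to another. We must show that such chains are not exponentially more likely than a single excursion. We use a height function in the tradition of Eskin, Margulis and Mozes \cite{emm,em}, as do \cite{kklm,gs,rw}. The idea of correcting parabolic contributions by a linear functional is due to Mor \cite{mo}. What is new is a choice of exponents that loses nothing in any root system (Proposition~\ref{prop:exponents}). Second, $p$ is piecewise linear, so the lower bound does not follow from the G\"artner--Ellis theorem. We obtain it by following a heteroclinic orbit in a flag variety (Lemma~\ref{lem:cone}).

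\medskip
{\bf Organization of the article.} Sections~\ref{sec:arith} and~\ref{sec:flows} collect what we need about arithmetic quotients and diagonal flows. Section~\ref{sec:rate} studies the function $p$ and selects the exponents. Section~\ref{sec:ld} proves Theorem~\ref{thm:main}(c). Section~\ref{sec:entropy} proves the remaining statements. In Section~\ref{sec:ex} we evaluate $\kappa$ in examples.

\section{Arithmetic quotients}\label{sec:arith}

In this section we fix notation and describe the position of a point in the cusp by a vector in the rational Weyl chamber. General references are \cite{bo,bt}.

\subsection{Roots and parabolic subgroups}
The group $G$ is connected and has no compact factors, and $\Gamma$ is an irreducible lattice. Fix a minimal rational parabolic subgroup $P_0$ and a maximal $\Q$-split torus in it, with Lie algebra $\fa_0$. Choose an Iwasawa decomposition $G=KAN$ with $\fa_0\subset\fa=\operatorname{Lie}(A)$ and $AN\subset P_0$. Define $\iw(g)\in\fa$ by $g\in K\exp(\iw(g))N$. We identify $\fa$ with its dual by the Killing form. Let $\Sigma$ be the set of restricted roots, with positive roots $\Sigma^+$ and root spaces $\fg_\beta$. Sums of roots are always taken with multiplicity.

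The non-zero orthogonal projections of $\Sigma$ to $\fa_0$ form an irreducible root system $\Phi$. It has base $\Delta$, Weyl group $W_0$, fundamental weights $\varpi_\alpha$ and closed chamber $\cC$. Each $\chi_\alpha$ is a positive multiple of $\varpi_\alpha$.

Write $\rho=\rho_0+\rho'$, where $\rho_0\in\fa_0$ is the half sum of the positive roots of $\Phi$, and $\rho'$ is the half sum of the positive roots vanishing on $\fa_0$. Every element of $W_0$ is the restriction of an element of $W$ that preserves $\fa_0$ \cite[\S5]{bt}. After composing with an element of the Weyl group of the centralizer of $\fa_0$, we may assume that this extension fixes $\rho'$.

For $J\subset\Delta$ let $\fa_J\subset\fa_0$ be the orthogonal complement of $J$. It has basis $\{\chi_\alpha:\alpha\notin J\}$. We write $\Lambda_J$ for the orthogonal projection of $\Lambda\in\fa_0$ to $\fa_J$. We write $\cC_J$ for the set of $Y\in\cC$ such that $\ip\alpha Y=0$ exactly when $\alpha\in J$.

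\subsection{Reduction theory}
Let $\fn_\alpha$ be the Lie algebra of the unipotent radical of $P_\alpha$. Let $v_\alpha$ span its top exterior power, and let $V_\alpha\subset\bigwedge\fg$ be the rational representation generated by this line. The stabilizer of the line is $P_\alpha$. Give $V_\alpha$ a $K$-invariant Euclidean norm for which the weight spaces of $\fa$ are orthogonal and $\|v_\alpha\|=1$. Then
\begin{equation}\label{eq:iwasawa}
\|gv_\alpha\|=e^{\ip{\chi_\alpha}{\iw(g)}}.
\end{equation}
The space $V_\alpha$ is generated from $v_\alpha$ by the radical opposite to $\fn_\alpha$. Hence the $\fa_0$-weight space of $\chi_\alpha$ is $\R v_\alpha$, and every other weight is $\chi_\alpha-\alpha$ minus a non-negative combination of $\Delta$.

Fix a $\Gamma$-invariant lattice $L_\alpha\subset V_\alpha(\Q)$. Define $\lambda_\alpha:X\to(0,\infty)$ and $Y:X\to\fa_0$ by
\[
\lambda_\alpha(g\Gamma)=\min_{0\ne z\in L_\alpha}\|gz\|,\qquad \ip{\chi_\alpha}{Y(x)}=-\log\lambda_\alpha(x)\quad(\alpha\in\Delta).
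\]

\begin{lemma}\label{lem:red}
\begin{enumerate}
\item The map $Y$ is continuous and proper, and each $\ip\alpha{Y(x)}$ is bounded below. The quantity $\sup_x|Y(gx)-Y(x)|$ is bounded when $g$ ranges over a compact set.
\item For every compact $\Omega\subset G$ there is $R_0$ with the following property. For each $x\in X$ there is $k_x\in K$ such that
\[
\ip{\chi_\alpha}{Y(gx)-Y(x)}=-\ip{\chi_\alpha}{\iw(gk_x)}
\]
whenever $g\in\Omega$ and $\ip\alpha{Y(x)}\ge R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the existence of Siegel sets \cite[\S15]{bo}. There are a constant $c_0$, a finite set $\Xi\subset\mathbf G(\Q)$, and a compact set $\omega\subset P_0$ on which all rational characters of $P_0$ have modulus one, such that every $x$ can be written as
\[
x=g_0q\Gamma,\qquad g_0=k\exp(-Z)b,
\]
with $k\in K$, $b\in\omega$, $q\in\Xi$, $Z\in\fa_0$ and $\ip\alpha Z\ge-c_0$ for all $\alpha\in\Delta$. The elements $\exp(-Z)b\exp(Z)$ stay in a compact set, so $\|g_0z\|\asymp\|\exp(-Z)z\|$ for $z\in V_\alpha$.

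The $\fa_0$-weight spaces are rational. Therefore the non-zero weight components of vectors in $qL_\alpha$ are bounded away from zero. It follows that
\begin{equation}\label{eq:gap}
\|g_0z\|\ge c\,e^{\ip\alpha Z-\ip{\chi_\alpha}Z}\qquad\text{for }z\in qL_\alpha\setminus\R v_\alpha,
\end{equation}
while $g_0v_\alpha=\pm e^{-\ip{\chi_\alpha}Z}kv_\alpha$. Thus $\lambda_\alpha(x)\asymp e^{-\ip{\chi_\alpha}Z}$, that is, $|Y(x)-Z|$ is uniformly bounded. This gives properness and the lower bounds in (a). The rest of (a) is immediate from the definition.

Suppose that $\ip\alpha{Y(x)}$ is large in terms of $\Omega$. By \eqref{eq:gap}, the minima defining $\lambda_\alpha(x)$ and $\lambda_\alpha(gx)$ for $g\in\Omega$ are both attained at a generator of $qL_\alpha\cap\R v_\alpha$. Hence $\lambda_\alpha(gx)=\lambda_\alpha(x)\|gkv_\alpha\|$. By \eqref{eq:iwasawa}, part (b) holds with $k_x=k$.
\end{proof}

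\section{Diagonal flows}\label{sec:flows}

This section records three standard facts about $(a_t)$.

Let $Q^-$ be the parabolic subgroup of those $g$ for which $a_tga_{-t}$ is bounded for $t\ge0$. Give $G$, $U$ and $Q^-$ the right invariant metrics induced by an inner product on $\fg$ for which $\ad H$ is symmetric. Let $B_r$, $B_r^U$ and $B_r^-$ be their closed balls about the identity, and give $X$ the quotient metric. For $t\ge0$, conjugation by $a_t$ does not expand $Q^-$. Conjugation by $a_{-t}$ contracts $U$ at a uniform exponential rate and multiplies its Haar measure by $e^{-\hmax t}$. The product map $Q^-\times U\to G$ is a diffeomorphism onto an open set.

\subsection{Spherical functions}
By Kostant's convexity theorem, $\iw(a_tk)$ lies in the convex hull of the orbit $W(tH)$ for $k\in K$. By Harish-Chandra's estimate, $\int_Ke^{-\ip\rho{\iw(a_tk)}}dk$ is at most a polynomial in $t$ times $e^{-t\ip\rho H}$. See \cite[\S4.6]{gv}. Consequently, for $\Lambda\in\fa$, $\eps>0$ and $t\ge0$,
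\begin{equation}\label{eq:spherical}
\int_Ke^{-\ip\Lambda{\iw(a_tk)}}\,dk\le C_\eps\,e^{t(p(\Lambda)+\eps)} .
\end{equation}

\subsection{Entropy and boxes}

\begin{lemma}\label{lem:boxes}
Let $\tau>0$, let $\mu$ be an ergodic $a_\tau$-invariant probability measure, and let $\mu(S)>0$. There is $x\in X$ such that the number $N_n$ of boxes of order $n\tau$ needed to cover $\{u\in B_1^U:ux\in S\}$ satisfies $\liminf_n\frac1n\log N_n\ge h_\mu(a_\tau)$.
\end{lemma}

\begin{proof}
Let $\mu^U_y$ be the leafwise measures, normalized by $\mu_y^U(B_1^U)=1$. By \cite[Theorem 7.6 and its proof]{el}, for almost every $y$,
\[
-\tfrac1n\log\mu_y^U(a_{-n\tau}B_2^Ua_{n\tau})\longrightarrow h_\mu(a_\tau).
\]
Shrink $S$ so that the convergence is uniform on $S$, and so that $\mu_x^U(Eu)=\mu_x^U(B_1^Uu)\,\mu^U_{ux}(E)$ whenever $x,ux\in S$. For almost every $x\in S$, the set in the statement has positive $\mu_x^U$-measure. A box of order $n\tau$ that contains a point $u$ of this set lies in $a_{-n\tau}B_2^Ua_{n\tau}u$. Its measure is therefore at most $\mu_x^U(B_2^U)e^{-n(h_\mu(a_\tau)-o(1))}$.
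\end{proof}

\subsection{Connecting orbits}
The flow is mixing for $m$, by the Howe--Moore theorem. The next lemma is Margulis' thickening argument; compare \cite{km}.

\begin{lemma}\label{lem:glue}
For every compact $D\subset X$ and $r>0$ there is $\ell>0$ such that, for all $x,z\in D$, some $u\in B_r^U$ satisfies $a_\ell ux\in B_r^-z$.
\end{lemma}

\begin{proof}
Let $r'$ be small. By mixing and compactness there is $\ell>0$ such that, for all $x,z\in D$, we have $a_\ell gx=g'z$ for some $g,g'\in B_{r'}$. Write $g=q_1u_1$ and $(a_\ell q_1a_{-\ell})^{-1}g'=u_2^{-1}q_2$, where $q_i\in Q^-$ and $u_i\in U$ have size $O(r')$. Then $u=a_{-\ell}u_2a_\ell u_1$ satisfies $a_\ell ux=q_2z$.
\end{proof}

\section{Rate functions}\label{sec:rate}

In this section we study the function $p$ and choose the exponents of our height function.

The function $p$ is convex and piecewise linear, and $p(0)=0$. Since elements of $W_0$ extend to elements of $W$ fixing $\rho'$, for $\Lambda,\Lambda'\in\fa_0$ we have
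\begin{equation}\label{eq:hull}
\rho_0-\Lambda'\in\operatorname{conv}W_0(\rho_0-\Lambda)\quad\Longrightarrow\quad p(\Lambda')\le p(\Lambda).
\end{equation}
In particular $p(\Lambda)=p(\Lambda')$ if $\rho_0-\Lambda$ and $\rho_0-\Lambda'$ are conjugate under $W_0$.

For $\alpha\in J\subset\Delta$, let $\nu_{J,\alpha}$ be the sum of the positive roots of $\Phi$ that lie in the span of $J$ and involve $\alpha$. Thus $\nu_{\Delta,\alpha}=\chi_\alpha$. Let $w_0$ be the longest element of $W_0$, and put $\alpha^*=-w_0\alpha$.

\begin{lemma}\label{lem:p}
\begin{enumerate}
\item Let $\alpha\in J$ and $\Lambda\in\fa_J$. Then $p(\Lambda+s\nu_{J,\alpha})\le p(\Lambda)$ for $s\in[0,1]$, and the opposite inequality holds for $s\ge1$.
\item We have $p(s\chi_\alpha)=p((1-s)\chi_{\alpha^*})$. If $\alpha^*=\alpha$, then $\kappa_\alpha=-p(\chi_\alpha/2)$.
\item The minimum defining $\kappa_\alpha$ is attained in $(0,1)$, and $0<\kappa_\alpha\le\hmax/2$.
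\end{enumerate}
\end{lemma}

\begin{proof}
(a) Changing the sign of the roots that make up $\nu_{J,\alpha}$ gives another positive system for the roots spanned by $J$. So some element of the Weyl group of $J$ maps $\rho_0-\Lambda$ to $\rho_0-\Lambda-\nu_{J,\alpha}$. The convex function $s\mapsto p(\Lambda+s\nu_{J,\alpha})$ thus takes the same value at $0$ and $1$.

(b) Let $w_J$ be the longest element of the Weyl group of $J=\Delta\setminus\{\alpha\}$. It fixes $\chi_\alpha$ and negates $\rho_0-\chi_\alpha/2$. Hence $w_0w_J$ maps $\rho_0-s\chi_\alpha$ to $\rho_0-(1-s)\chi_{\alpha^*}$. The second assertion follows by convexity.

(c) The vector $\chi_\alpha$ is dominant, and it is non-zero in each simple factor of $G$, because $\mathbf G$ is almost $\Q$-simple. So $\ip{\chi_\alpha}H>0$, and $p(s\chi_\alpha)=-s\ip{\chi_\alpha}H<0$ for small $s>0$. Also $p(\chi_\alpha)=p(0)=0$. Finally, every $W$-orbit has mean zero, so $p\ge-\ip\rho H$.
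\end{proof}

\begin{definition}
A pair $(J,\Lambda)$, with $J\subsetneq\Delta$ and $\Lambda\in\fa_0$, is \emph{admissible} if $p(\Lambda_J)\le-\kappa$.
\end{definition}

The following proposition is the reason why chains of overlapping excursions gain nothing.

\begin{proposition}\label{prop:exponents}
There is a finite set $\cL\subset\cC$ such that the function $\psi(Y)=\max_{\Lambda\in\cL}\ip\Lambda Y$ has the following property. For every $J\subsetneq\Delta$ and $Y\in\cC_J$, there is $\Lambda\in\cL$ such that $\psi(Y)=\ip\Lambda Y$ and $(J,\Lambda)$ is admissible.
\end{proposition}

\begin{proof}
We distinguish three cases according to the type of $\Phi$.

\smallskip
\emph{Case 1: $\Phi$ is neither $A_r$ with $r\ge2$ nor $E_6$.} Take $\cL=\{\rho_0\}$. If $J'=J\cup\{\alpha\}$ with $\alpha\notin J$, then $(\rho_0)_J=(\rho_0)_{J'}+\nu_{J',\alpha}/2$. By Lemma~\ref{lem:p}(a), $p((\rho_0)_J)\le p((\rho_0)_{J'})$. It therefore suffices to treat $J=\Delta\setminus\{\alpha\}$, that is, to prove $p(\chi_\alpha/2)\le-\kappa$.

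If $\alpha^*=\alpha$, this is Lemma~\ref{lem:p}(b). Otherwise $\Phi=D_r$ with $r=2l+1\ge5$, and $\alpha$ is one of the two spin nodes. Let $\alpha_1$ be the first node, so that $\alpha_1^*=\alpha_1$. In standard coordinates, and up to a common positive factor, the dominant conjugates of $\rho_0-\chi_{\alpha_1}/2$ and $\rho_0-\chi_\alpha/2$ are
\[
(r-2,r-3,\dots,1,0,0)\qquad\text{and}\qquad(l,l,l-1,l-1,\dots,1,1,0).
\]
Their difference has entries $l-1-\lfloor i/2\rfloor\ge0$ for $i\le r-2$, followed by $-1$ and $0$. The first entry is at least $1$, so all partial sums are non-negative. The difference is thus a non-negative combination of simple roots, and the second vector lies in the convex hull of the orbit of the first. By \eqref{eq:hull}, $p(\chi_\alpha/2)\le p(\chi_{\alpha_1}/2)\le-\kappa$.

\smallskip
In the two remaining cases all roots of $\Phi$ have the same multiplicity. We rescale the fundamental weights so that $\rho_0=\sum_\alpha\varpi_\alpha$. Then
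\[
\nu_{J,\alpha}=n(J,\alpha)\big(\varpi_\alpha-(\varpi_\alpha)_J\big),
\]
where $n(J,\alpha)$ depends only on $\alpha$ and the component of $J$ containing it. It equals $l+1$ at an end of $A_l$, it equals $8$ at the end of the long arm of $D_5$, and it equals $12$ at the end of a long arm of $E_6$. Lemma~\ref{lem:p}(a), applied with $\Lambda=(s\varpi_\alpha)_J$, gives
\begin{equation}\label{eq:conv}
p((s\varpi_\alpha)_J)\le p(s\varpi_\alpha)\qquad\text{if }\alpha\notin J\text{ or }s\ge n(J,\alpha).
\end{equation}

\smallskip
\emph{Case 2: $\Phi=A_{n-1}$ with $n\ge3$.} Here $\chi_{\alpha_1}=n\varpi_1$. By Lemma~\ref{lem:p} there is $s\in(0,n)$ with
\[
p(s\varpi_1)=p((n-s)\varpi_{n-1})=-\kappa_{\alpha_1}\le-\kappa .
\]
Take $\cL=\{s\varpi_1,(n-s)\varpi_{n-1}\}$. Write $Y\in\cC_J$ as $Y_1\ge\dots\ge Y_n$ with $\sum Y_i=0$. Up to a common positive factor, the two linear forms are $sY_1$ and $-(n-s)Y_n$.

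Let $i$ be the number of coordinates equal to $Y_1$, and $j$ the number equal to $Y_n$. Then $i+j\le n$. By \eqref{eq:conv}, the first form is admissible for $J$ if $i\le s$, and the second if $j\le n-s$. If both inequalities hold, we are done. If $i>s$, then $j<n-s$ and
\[
0\ge iY_1+(n-i)Y_n\ge sY_1+(n-s)Y_n .
\]
So the second form is both admissible and maximal. The case $j>n-s$ is symmetric.

\smallskip
\emph{Case 3: $\Phi=E_6$.} We use Bourbaki's numbering, in which $1,3,4,5,6$ is a chain and $2$ is attached to $4$. As before, there are $s,s'>0$ with $s+s'=12$ and $p(s\varpi_1)=p(s'\varpi_6)=-\kappa_{\alpha_1}$. Take $\cL=\{s\varpi_1,s'\varpi_6\}$. After relabelling by the symmetry of the diagram, we may assume that $s\ge6\ge s'$. Up to a common positive factor,
\[
(\ip{\varpi_1}{\varpi_j})_{j}=(4,3,5,6,4,2),\qquad(\ip{\varpi_6}{\varpi_j})_{j}=(2,3,4,6,5,4).
\]

If $\alpha_1\in J$, then either its component is of type $A_l$ with $l\le5$ and has $\alpha_1$ as an end, or $J=\{\alpha_1,\dots,\alpha_5\}$, of type $D_5$. By \eqref{eq:conv}, the pair $(J,s\varpi_1)$ is admissible unless $J=\{\alpha_1,\dots,\alpha_5\}$ and $s<8$. In that exceptional case $Y$ is a multiple of $\varpi_6$ and $4s'>2s$. So $s'\varpi_6$ is maximal, and it is admissible because $\alpha_6\notin J$.

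In all other cases we are done unless $s'\ip{\varpi_6}Y>s\ip{\varpi_1}Y$. Suppose that this inequality holds. Since $\ip{\varpi_6}Y\le2\ip{\varpi_1}Y$, we get $s'>4$. Since $\ip{\varpi_6}{\varpi_j}\le\ip{\varpi_1}{\varpi_j}$ for $j\le4$, the set $J$ cannot contain both $\alpha_5$ and $\alpha_6$. Hence $\alpha_6\notin J$ or $n(J,\alpha_6)=2<s'$. By \eqref{eq:conv}, the pair $(J,s'\varpi_6)$ is admissible.
\end{proof}

\begin{remark}\label{rem:first}
In Cases 2 and 3 the proof works with $\kappa_{\alpha_1}$ in place of $\kappa$. Taking $J=\Delta\setminus\{\alpha\}$ shows that $\kappa_\alpha\ge\kappa_{\alpha_1}$ for all $\alpha$. So $\kappa=\kappa_{\alpha_1}$ in these cases. The pair of exponents in Case 2 is suggested by the growth of the Epstein zeta function in its critical strip.
\end{remark}

\section{Large deviations}\label{sec:ld}

In this section we prove Theorem~\ref{thm:main}(c). We prove both bounds in stronger forms, Propositions~\ref{prop:cover} and~\ref{prop:lower}, which are used again in Section~\ref{sec:entropy}.

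\subsection{Proof of the upper bounds}
We first turn $\psi$ into a height function on $X$.

\begin{proposition}\label{prop:height}
For every $\eps>0$ there is $C$ with the following property. For every $\tau\ge1$ there are a continuous function $F:X\to[1,\infty)$ and a compact set $X_0\subset X$ such that:
\begin{enumerate}
\item $F(gx)\le CF(x)$ for all $x\in X$ and $g\in KB_3$;
\item $\int_KF(a_\tau kx)\,dk\le Ce^{\eps\tau}F(x)$ for all $x\in X$;
\item $\int_KF(a_\tau kx)\,dk\le Ce^{(\eps-\kappa)\tau}F(x)$ for all $x\notin X_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi:\fa_0\to\cC$ be the nearest point projection, as in Langlands' combinatorial lemma. The set $\pi^{-1}(\cC_J)$ consists of the vectors $Y'-\sum_{\alpha\in J}c_\alpha\alpha$ with $Y'\in\cC_J$ and $c_\alpha\ge0$. On this set $\pi(Y)=Y_J$.

Let $\varrho\in\fa_0$ satisfy $\ip\alpha\varrho=1$ for all $\alpha\in\Delta$. For $R>0$ put
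\[
\psi_R(Y)=\psi(\pi(Y-R\varrho)),\qquad \mathcal R_J=R\varrho+\pi^{-1}(\cC_J).
\]
The function $\psi_R$ is non-negative and Lipschitz, with a constant independent of $R$. Distinct simple roots have non-positive inner product, so
\begin{equation}\label{eq:far}
\ip\beta Y\ge R\qquad\text{for }Y\in\mathcal R_J\text{ and }\beta\notin J.
\end{equation}

Given $\tau$, let $R_0$ be provided by Lemma~\ref{lem:red}(b) for $\Omega=a_\tau K$. Let $r$ be an upper bound for $|Y(gx)-Y(x)|$ over $g\in\Omega$ and $x\in X$. Set
\[
R=|R_0|+r\max_{\beta\in\Delta}|\beta|+1,\qquad F(x)=\exp\psi_R(Y(x)).
\]
Part (a) follows from Lemma~\ref{lem:red}(a).

On $\mathcal R_\Delta$ all the forms $\ip{\varpi_\alpha}\cdot$ are bounded above. By Lemma~\ref{lem:red}(a), the set $X_0$ of those $x$ for which $Y(x)$ is within distance $r$ of $\mathcal R_\Delta$ is compact.

Fix $x\in X$ and $g\in\Omega$, and consider the segment from $Y(x)$ to $Y(gx)$. By Proposition~\ref{prop:exponents}, it splits into finitely many intervals with the following property. Each interval lies in some $\mathcal R_J$, and on it $\psi_R(Y)=\ip{\Lambda_J}{Y-R\varrho}$ for some $\Lambda\in\cL$, where either $(J,\Lambda)$ is admissible or $J=\Delta$. In the second case $\Lambda_J=0$ and $x\in X_0$.

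For every $J$ that occurs, \eqref{eq:far} gives $\ip\beta{Y(x)}\ge R_0$ for all $\beta\notin J$. Since $\Lambda_J$ is a combination of the $\chi_\beta$ with $\beta\notin J$, Lemma~\ref{lem:red}(b) gives
\[
\ip{\Lambda_J}{Y(gx)-Y(x)}=-\ip{\Lambda_J}{\iw(gk_x)}.
\]
The increment of $\psi_R$ along the segment is a convex combination of these numbers. Therefore
\[
F(gx)\le F(x)\Big(\mathbf 1_{X_0}(x)+\sum_{(J,\Lambda)}e^{-\ip{\Lambda_J}{\iw(gk_x)}}\Big),
\]
where the sum is over all admissible pairs with $\Lambda\in\cL$. Put $g=a_\tau k$, integrate over $k\in K$, and apply \eqref{eq:spherical}. This gives (b) and (c).
\end{proof}

\begin{proposition}\label{prop:cover}
For every $\eps>0$ there are $\tau\ge1$, a continuous function $F:X\to[1,\infty)$ and a compact set $X_1$ of positive measure with the following property. For all $x\in X$, $n\ge1$ and $i\ge0$, the set
\[
\big\{u\in B_1^U:\ a_{j\tau}ux\notin X_1\text{ for at least $i$ values of }j\in\{0,\dots,n-1\}\big\}
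\]
can be covered by at most $F(x)e^{\tau((\hmax+\eps)n-\kappa i)}$ boxes of order $n\tau$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:height} with $\eps/2$. Below, $C$ denotes constants independent of $\tau$. Let $\cV$ be a maximal subset of $a_\tau B_1^Ua_{-\tau}$ whose points are at mutual distance greater than $1$. Then $a_\tau B_1^Ua_{-\tau}\subset B_1^U\cV$. The sets $B^U_{1/2}v$, $v\in\cV$, are disjoint and lie in $a_\tau B_2^Ua_{-\tau}$. Using part (a) twice,
\[
\sum_{v\in\cV}F(va_\tau x)\le Ce^{\hmax\tau}\int_{B_2^U}F(a_\tau ux)\,du\le Ce^{\hmax\tau}\int_{KB_3}F(a_\tau gx)\,dg .
\]
In the second step we thickened $B_2^U$ to $B_1^-B_2^U\subset B_3$ and used $a_\tau B_1^-a_{-\tau}\subset B_1^-$.

The last integral equals $\int_{KB_3}\int_KF(a_\tau kgx)\,dk\,dg$. Put $X_0'=(KB_3)^{-1}X_0$, and fix $\tau$ so large that all the constants are absorbed by $e^{\eps\tau/2}$. Parts (a), (b) and (c) give
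\begin{equation}\label{eq:step}
\sum_{v\in\cV}F(va_\tau x)\le\exp\big(\tau(\hmax+\eps-\kappa\mathbf 1_{X\setminus X_0'}(x))\big)F(x).
\end{equation}

To a word $(v_1,\dots,v_n)\in\cV^n$ associate the points $x_0=x$ and $x_j=v_ja_\tau x_{j-1}$. Iterating \eqref{eq:step},
\[
\sum_{(v_1,\dots,v_n)}e^{\kappa\tau\#\{0\le j<n:\ x_j\notin X_0'\}}F(x_n)\le e^{(\hmax+\eps)\tau n}F(x).
\]
Since $F\ge1$, at most $F(x)e^{\tau((\hmax+\eps)n-\kappa i)}$ words have $i$ or more indices $j<n$ with $x_j\notin X_0'$.

Each $u\in B_1^U$ gives rise to a word, through $b_0=u$ and $a_\tau b_{j-1}a_{-\tau}=b_jv_j$ with $b_j\in B_1^U$ and $v_j\in\cV$. Then $a_{j\tau}u=b_jv_ja_\tau\cdots v_1a_\tau$. So $a_{j\tau}ux=b_jx_j$, and all $u$ with the same word lie in one box of order $n\tau$. It remains to take for $X_1$ any compact set of positive measure containing $B_1^UX_0'$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}(c)]
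We may assume that $\eps<\kappa$. Let $E(n,i)$ be the set of $x$ with $a_{j\tau}x\notin X_1$ for at least $i$ values of $j\in\{0,\dots,n-1\}$. A box of order $n\tau$ has measure $Ce^{-\hmax n\tau}$. By Proposition~\ref{prop:cover} and Fubini's theorem,
\[
m(X_1\cap E(n,i))\le Ce^{\tau(\eps n-\kappa i)}.
\]
By ergodicity, almost every $x$ equals $a_{l\tau}y$ with $y\in X_1$ for some smallest $l\ge0$. If $x\in E(n,i)$ with $i\ge1$, then $y\in E(n+l,i+l-1)$. Summing over $l$ and using the invariance of $m$ gives $m(E(n,i))\le C'e^{\tau(\eps n-\kappa i)}$.

If $D\supset\bigcup_{0\le t\le\tau}a_tX_1$, then $R_T(D,\delta)\subset E(\lceil T/\tau\rceil,\lceil\delta T/\tau\rceil)$. The bound follows.
\end{proof}

\subsection{Proof of the lower bounds}
Fix $\alpha\in\Delta$ with $\kappa_\alpha=\kappa$, and write $P=P_\alpha$, $\chi=\chi_\alpha$ and $v=v_\alpha$. Let $P^v$ be the stabilizer of the vector $v$. Since $P$ is maximal, the identity component of the corresponding algebraic group has no non-trivial rational characters. So $\Gamma_v=\Gamma\cap P^v$ is a lattice in $P^v$, by the theorem of Borel and Harish-Chandra.

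In particular the cone $Z=Gv\cong G/P^v$ carries a smooth $G$-invariant measure $\zeta$. The group $P$ acts on $v$ by the determinant of its action on $\fn_\alpha$, whose modulus is its modular character. Hence
\begin{equation}\label{eq:scale}
\zeta(\theta S)=\theta\,\zeta(S)\qquad(S\subset Z,\ \theta>0).
\end{equation}

\begin{lemma}\label{lem:cone}
There is $C>1$ such that, for all $T\ge0$,
\[
\zeta\big\{z\in Z:\ \|z\|,\ \|a_Tz\|\in[C^{-1},C]\big\}\ge C^{-1}e^{-\kappa T}.
\]
\end{lemma}

\begin{proof}
We represent elements of $W$ by elements of $K$. For $w\in W$ put $\sigma(w)=\ip{w\chi}H$, so that $a_twv=e^{t\sigma(w)}wv$. Define
\[
\fc^\pm(w)=\bigoplus_{\beta\in\pm\Sigma^+,\ \ip\beta{w\chi}<0}\fg_\beta,\qquad d(w)=\operatorname{tr}\big(\ad H|_{\fc^+(w)}\big).
\]
For $z\in Z$ let $\fp_z$ be the Lie algebra of the stabilizer of the line $\R z$. The space $\fc^+(w)\oplus\fc^-(w)$ is a complement to $\fp_{wv}$, and $\ad H$ has trace $-\sigma(w)$ on it. So the trace on $\fc^-(w)$ is $-\sigma(w)-d(w)$.

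\smallskip
\emph{Step 1: choice of two fixed points.} Let $s$ minimize $p(s\chi)$, and let $W_s$ be the set of $w\in W$ for which $w(\rho-s\chi)$ is dominant. The vector $\rho-w\rho$ is the sum of the positive roots $\beta$ with $w^{-1}\beta$ negative, and these include the roots of $\fc^+(w)$. Hence
\begin{equation}\label{eq:cost}
\kappa=\ip{\rho-w\rho}H+s\sigma(w)\ge d(w)+s\sigma(w)\qquad(w\in W_s).
\end{equation}

Each one-sided derivative of $s'\mapsto p(s'\chi)$ at $s$ equals $-\sigma(w)$ for some $w\in W_s$. By minimality, $\sigma$ takes both a non-positive and a non-negative value on $W_s$. The stabilizer of a dominant vector is generated by simple reflections, so $W_s$ is connected under left multiplication by simple reflections. Thus there are $w,w'\in W_s$ such that either
\begin{itemize}
\item[(i)] $w=w'$ and $\sigma(w)=0$, or
\item[(ii)] $w'=s_\gamma w$ for a simple root $\gamma$ of $\Sigma$, and $\sigma(w)<0<\sigma(w')$.
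\end{itemize}

\smallskip
\emph{Step 2: a chart.} We find a submanifold $\cO\subset Z$ and a point $z_0\in\cO$ with two properties. First, uniformly in $z\in\cO$ and $t\ge0$,
\begin{equation}\label{eq:hetero}
\|a_{-t}z\|\asymp e^{-t\sigma(w)},\qquad\|a_tz\|\asymp e^{t\sigma(w')}.
\end{equation}
Second, the map
\[
\Psi:\fc^+(w')\times\fc^-(w)\times\cO\to Z,\qquad\Psi(y^+,y^-,z)=\exp(y^+)\exp(y^-)z,
\]
is a local diffeomorphism at $(0,0,z_0)$. In case (i), take $z_0=wv$ and let $\cO$ be a short interval around $z_0$ in its ray.

In case (ii) we have $\ip\gamma H>0$ and $\ip\gamma{w\chi}<0<\ip\gamma{w'\chi}$. Let $L_\gamma$ be the standard Levi subgroup of $G$ with simple root $\gamma$. Let $U_{\pm\gamma}$ be its root groups, and write $\fg=\fn^-\oplus\mathfrak l_\gamma\oplus\fn^+$ for the corresponding decomposition. Choose $u_0\in U_\gamma\setminus\{1\}$ and put $z_0=u_0wv$. Let $\cO$ be a small neighbourhood of $z_0$ in $\R_{>0}U_\gamma wv$.

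The group $U_{-\gamma}$ fixes $wv$. By the Bruhat decomposition of $L_\gamma$, every $z\in\cO$ also lies in $\R^\times U_{-\gamma}w'v$, with bounded factors. This proves \eqref{eq:hetero}. It also shows that the line $\R a_tz_0$ tends to $\R w'v$ as $t\to+\infty$, and to $\R wv$ as $t\to-\infty$.

The three summands of $\fg$ are $L_\gamma$-invariant. So for $z$ in the $L_\gamma$-orbit of $wv$, the algebra $\fp_z$ is the sum of its intersections with them, and these intersections depend continuously on the line $\R z$. The space $\fc^+(w')$ is a complement to $\fp_{w'v}\cap\fn^+$ in $\fn^+$. It is therefore a complement to $\fp_{a_tz_0}\cap\fn^+$ for large $t$. Since it is $\Ad(a_t)$-invariant, it is a complement to $\fp_{z_0}\cap\fn^+$. Letting $t\to-\infty$, we see in the same way that $\fc^-(w)$ is a complement to $\fp_{z_0}\cap\fn^-$ in $\fn^-$. Finally, $U_\gamma$ acts freely on the orbit of the line $\R wv$, and this orbit is open in the $L_\gamma$-orbit. Hence $d\Psi$ is invertible at $(0,0,z_0)$.

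\smallskip
\emph{Step 3: the volume.} Write $T=T_1+T_2$ with $T_1,T_2\ge0$ and $T_1\sigma(w)+T_2\sigma(w')=0$. Shrink $\cO$, and fix small balls $\cO^+\subset\fc^+(w')$ and $\cO^-\subset\fc^-(w)$ about zero, so that $\Psi$ is a diffeomorphism with Jacobian bounded below on $\cO^+\times\cO^-\times\cO$. The set
\[
S=\Psi\big(\Ad(a_{-T_2})\cO^+\times\Ad(a_{T_1})\cO^-\times\cO\big)
\]
satisfies $\zeta(S)\ge c\exp\big(-T_2d(w')-T_1(d(w)+\sigma(w))\big)$.

For $y^\pm$ as in the definition of $S$, the elements $a_t\exp(y^+)\exp(y^-)a_{-t}$ are uniformly bounded for $t\in[-T_1,T_2]$. Put $\theta=e^{T_1\sigma(w)}=e^{-T_2\sigma(w')}$. By \eqref{eq:hetero}, every $z\in\theta a_{-T_1}S$ has $\|z\|\asymp\|a_Tz\|\asymp1$. By \eqref{eq:scale} and \eqref{eq:cost},
\[
\zeta(\theta a_{-T_1}S)\ge c\,e^{-T_1d(w)-T_2d(w')}\ge c\,e^{-\kappa T}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lower}
For every compact $D\subset X$ there are a compact set $\widehat D\subset X$ and $c>0$ such that, for all $T\ge0$,
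\[
m\big\{x\in\widehat D:\ a_Tx\in\widehat D\text{ and }a_tx\notin D\text{ for all }t\in[0,T]\big\}\ge c\,e^{-\kappa T}.
\]
\end{proposition}

\begin{proof}
For small $\theta>0$ let $Z_0=\{z\in Z:\theta C^{-1}\le\|z\|\le\theta C\}$ and $Z_T=Z_0\cap a_{-T}Z_0$. By Lemma~\ref{lem:cone} and \eqref{eq:scale}, $\zeta(Z_T)\ge\theta C^{-1}e^{-\kappa T}$.

The function $t\mapsto\|a_tz\|^2$ is a positive combination of exponentials, so it is convex. Thus $\|a_tz\|\le\theta C$ for $z\in Z_T$ and $t\in[0,T]$. A non-zero multiple of $v$ lies in $L_\alpha$, and $\lambda_\alpha$ is bounded away from zero on $D$. We may therefore fix $\theta$ so that $gv\in Z_T$ implies $a_tg\Gamma\notin D$ for all $t\in[0,T]$.

Consider the equivariant map $G/\Gamma_v\to Z$. Its fibres have finite volume. So the Haar measure on $G/\Gamma_v$ is $\widetilde m=\int m_z\,d\zeta(z)$, where the $m_z$ are probability measures on the fibres and $g_*m_z=m_{gz}$. As $Z_0$ is compact, there is a compact set $\widetilde D\subset G/\Gamma_v$ with $m_z(\widetilde D)\ge3/4$ for all $z\in Z_0$. For $z\in Z_T$ we get $m_z(\widetilde D\cap a_{-T}\widetilde D)\ge1/2$. Hence the part of $\widetilde D\cap a_{-T}\widetilde D$ lying over $Z_T$ has measure at least $\zeta(Z_T)/2$.

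The covering $G/\Gamma_v\to X$ has bounded multiplicity on $\widetilde D$. The proposition follows, with $\widehat D$ the image of $\widetilde D$.
\end{proof}

Applying Proposition~\ref{prop:lower} with $\delta T$ in place of $T$ gives the lower bound in Theorem~\ref{thm:main}(c), for every compact set $D$.

\section{Entropy at infinity}\label{sec:entropy}

We now pass from Haar measure to arbitrary invariant measures.

\subsection{Semicontinuity of the entropy}
The passage from a covering estimate to an entropy inequality follows the method of \cite{elmv,ek,ekp}.

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:main}(b)]
Fix $\eps>0$, let $\tau,F,X_1$ be given by Proposition~\ref{prop:cover}, and write $f=a_\tau$. Let $D\supset X_1$ be compact, let $\ell\ge1$ be an integer, and let $D'$ be a compact set containing $f^jD$ for $|j|\le\ell$. We take $D$ and $D'$ with $\nu$-null boundaries.

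Choose $r>0$ such that $g\mapsto gy$ is injective on $B_r$ for every $y\in D'$. Choose $r_1\in(0,r)$ with $a_\tau B_{r_1}a_{-\tau}\subset B_r$ and $U\cap B_{r_1}\subset B_1^U$. Let $\cP$ be a finite partition into sets with $\nu$-null boundaries. One atom is $X\setminus D'$. The others have diameter less than $r_1$, and each lies in $D$ or in $D'\setminus D$. Injectivity gives the following:
\begin{equation}\label{eq:nosplit}
\text{if $g\in B_{r_1}$ and $f(y),f(gy)$ lie in one atom inside $D'$, then $a_\tau ga_{-\tau}\in B_{r_1}$.}
\end{equation}

\begin{claim}
There is $C$, independent of $\ell$, with the following property. Let $x\in X$, and let $Q_0,\dots,Q_n$ be atoms, $i$ of which lie outside $D$. Then the set of $u\in B_1^U$ with $f^j(ux)\in Q_j$ for $0\le j\le n$ is covered by at most
\[
C_x\,C^{n/\ell}e^{(\hmax-\kappa+\eps)\tau i}
\]
boxes of order $n\tau$, where $C_x$ does not depend on $n$ or on the atoms.
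\end{claim}

We may assume that the set is non-empty. Call a maximal interval of times spent outside $D$ \emph{long} if it contains a time spent outside $D'$. There are at most $n/\ell+2$ long intervals. Cut $[0,n]$ at $0$, at $n$, and at the times just before and just after each long interval. All cuts other than $0$ and $n$ are times spent in $D$. If $j<j'$ are consecutive cuts, then either all times strictly between them are spent outside $D$, or all times in $[j,j']$ are spent in $D'$.

Suppose that we have a cover by boxes of order $j\tau$. Consider one of them that meets our set, say $a_{-j\tau}B_1^Ua_{j\tau}u_0$, and put $x'=f^j(u_0x)$. At time $j$ the corresponding points are $bx'$ with $b\in B_1^U$. Assume first that $j>0$, so that $x'\in B_1^UD$.

In the first case, Proposition~\ref{prop:cover} covers the relevant $b$ by at most $C_1e^{(\hmax-\kappa+\eps)\tau(j'-j-1)}$ boxes of order $(j'-j)\tau$. Here $C_1=e^{(\hmax+\eps)\tau}\max_{B_1^UD}F$.

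In the second case, divide $B_1^U$ into $C_2$ pieces of diameter less than the injectivity radius of $D$. The number $C_2$ depends only on $D$. If $b,b'$ are relevant and lie in the same piece, then $bx',b'x'\in Q_j$ forces $b'b^{-1}\in B_{r_1}$. By \eqref{eq:nosplit} and induction, the conjugate of $b'b^{-1}$ by $a_{(j'-j)\tau}$ lies in $U\cap B_{r_1}$. So each piece needs only one box of order $(j'-j)\tau$.

In both cases we obtain a cover by boxes of order $j'\tau$. For $j=0$ the same argument applies, with constants depending on $x$ and $D'$. Multiplying the bounds proves the claim.

Let $\mu$ be an ergodic $f$-invariant probability measure. By the Shannon--McMillan--Breiman, Birkhoff and Egorov theorems, there is a set $S$ of positive measure whose points follow at most $e^{n(h_\mu(f,\cP)+o(1))}$ sequences $(Q_0,\dots,Q_n)$, each with $i\le n(\mu(X\setminus D)+o(1))$. The claim and Lemma~\ref{lem:boxes} give
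\[
h_\mu(f)\le h_\mu(f,\cP)+(\hmax-\kappa+\eps)\tau\,\mu(X\setminus D)+\frac{\log C}\ell .
\]
By ergodic decomposition, this holds for every $f$-invariant probability measure.

Apply it to $\mu_n$. On the one-point compactification of $X$, the measures $\mu_n$ converge to $\nu+(1-\nu(X))\delta_\infty$. After adding $\infty$ to the atom $X\setminus D'$, the partition $\cP$ has null boundary for this limit. Hence $\limsup_nh_{\mu_n}(f,\cP)\le\nu(X)h_{\nu/\nu(X)}(f)$. Dividing by $\tau$,
\[
\limsup_{n\to\infty}h(\mu_n)\le\nu(X)h\Big(\frac\nu{\nu(X)}\Big)+(\hmax-\kappa+\eps)(1-\nu(D))+\frac{\log C}{\ell\tau}.
\]
Now let $\ell\to\infty$, then let $D$ exhaust $X$, and finally let $\eps\to0$.
\end{proof}

\subsection{Variational principle at infinity}\label{ssec:vp}
To produce invariant measures, we concatenate the orbit segments of Proposition~\ref{prop:lower}.

Put $\cB_T(r)=\{g:a_tga_{-t}\in B_r\text{ for }0\le t\le T\}$, and fix $r_0\in(0,1)$ with $B_{3r_0}\subset B_1^-B_1^U$. If $qu\in\cB_T(3r_0)$ with $q\in B_1^-$ and $u\in B_1^U$, then $a_Tua_{-T}$ is bounded. So $\cB_T(3r_0)$ has Haar measure $O(e^{-\hmax T})$.

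Given a compact set $D$ and $T\ge1$, apply Proposition~\ref{prop:lower} to $B_2D$. In the resulting set choose a maximal subset $S$ such that $z'\notin\cB_T(3r_0)z$ for distinct $z,z'\in S$. Then $S$ is finite and
\begin{equation}\label{eq:block}
\#S\ge c(D)\,e^{(\hmax-\kappa)T}.
\end{equation}
We call $(D,\widehat D,T,S)$ a \emph{block}. Note that $\widehat D$ does not depend on $T$.

Fix $x\in X$, a small $r>0$ and a sequence of blocks $(D_j,\widehat D_j,T_j,S_j)$, $j\ge1$. Put $\widehat D_0=\{x\}$. Let $\ell_j$ be given by Lemma~\ref{lem:glue} for $r$ and a compact set containing $B_1\widehat D_{j-1}\cup\widehat D_j$. Put $t_j=\sum_{i\le j}(\ell_i+T_i)$.

Given $\mathbf z=(z_j)\in\prod S_j$, set $x_0=x$. Choose inductively $u_j\in B_r^U$ and $q_j\in B_r^-$, depending only on $z_1,\dots,z_j$, such that
\[
a_{\ell_j}u_jx_{j-1}=q_jz_j,\qquad\text{and put}\qquad x_j=a_{T_j}q_jz_j\in B_1\widehat D_j .
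\]
Let $\tilde u_j=a_{-t_{j-1}}u_ja_{t_{j-1}}$. Then $a_{t_j}\tilde u_j\cdots\tilde u_1x=x_j$. By contraction, $\tilde u_j\cdots\tilde u_1$ converges to an element $u(\mathbf z)\in U$ that depends continuously on $\mathbf z$. Moreover $a_{t_j}u(\mathbf z)x\in B^U_{Cr}x_j$, where $C$ depends only on $H$. Taking $r=r_0/(C+1)$, we obtain
\[
a_{t_j-T_j}u(\mathbf z)x\in\cB_{T_j}(r_0)z_j\qquad(j\ge1).
\]
It follows that $a_{t_j}u(\mathbf z)x\in B_1\widehat D_j$, and that
\begin{align}
&a_tu(\mathbf z)x\notin B_1D_j&&\text{for }t\in[t_j-T_j,t_j],\label{eq:out}\\
&u(\mathbf z')x\notin\cB_{t_j}(r_0)\,u(\mathbf z)x&&\text{if $z_i\ne z_i'$ for some $i\le j$}.\label{eq:sep}
\end{align}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
The inequality in (b), with $\nu=0$, gives $h_\infty\le\hmax-\kappa$.

For the converse, fix a compact set $D$. Take all the blocks equal to $(D,\widehat D,T,S)$, and take $x\in\widehat D$. Then we may take $\ell_j=\ell$, independent of $j$ and $T$. Let $\Omega$ be the closure of the union of the forward orbits of the points $u(\mathbf z)x$. It is compact and forward invariant. By \eqref{eq:out}, every invariant probability measure on $\Omega$ gives $D$ measure at most $\ell/(T+\ell)$.

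Let $\eta<r_0$ be less than half the injectivity radius of $\Omega$. By continuity, two points of $\Omega$ whose orbits stay $\eta$-close during $[0,t]$ differ by an element of $\cB_t(\eta)$. So \eqref{eq:sep} provides $(\#S)^j$ points that are $(t_j,\eta)$-separated. The topological entropy of $\Omega$ is therefore at least $(\log\#S)/(T+\ell)$.

By \eqref{eq:block} and the variational principle on $\Omega$, for large $T$ we get ergodic measures with compact support, with $\mu(D)$ arbitrarily small and entropy at least $\hmax-\kappa-o(1)$. Letting $D$ exhaust $X$ gives a sequence $\mu_n\to0$ with $h(\mu_n)\to\hmax-\kappa$. This proves (a). Since entropy is affine, the sequence $\nu+(1-\nu(X))\mu_n$ gives equality in (b).
\end{proof}

\subsection{Further consequences}

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
For (a), use $h(\nu/\nu(X))\le\hmax$ in Theorem~\ref{thm:main}(b). Sharpness is shown by convex combinations of $m$ with the measures $\mu_n$ just constructed.

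For (b), call the supremum $P$, and let $\nu$ be a vague limit of a maximizing sequence. Theorem~\ref{thm:main}(b) gives
\[
P\le\nu(X)h\Big(\frac\nu{\nu(X)}\Big)+\int\phi\,d\nu+(1-\nu(X))h_\infty\le\nu(X)P+(1-\nu(X))h_\infty .
\]
Since $P>h_\infty$, we get $\nu(X)=1$, and $\nu$ attains the supremum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Right translations preserve boxes, so for the upper bound it suffices to consider $u\in B_1^U$. Fix $\eps$ and apply Proposition~\ref{prop:cover}. If $ux$ diverges on average, then there is $n_0$ such that, for all $n\ge n_0$, at least $(1-\eps)n$ of the points $a_{j\tau}ux$, $0\le j<n$, lie outside $X_1$. For fixed $n_0$, the set of such $u$ is covered by $F(x)e^{n\tau(\hmax-\kappa+\eps+\eps\kappa)}$ boxes of order $n\tau$, for every $n\ge n_0$. Taking the union over $n_0$ and letting $\eps\to0$ gives the upper bound.

For the lower bound, use the construction of Section~\ref{ssec:vp} along an exhaustion of $X$ by compact sets. To the $i$-th set assign one block. By \eqref{eq:block}, we may choose its time $T$ so large that $\ell\le T/i$ and $\log\#S\ge(\hmax-\kappa-1/i)(T+\ell)$, for the connecting times $\ell$ that precede it. Repeat this block until the duration of the next one, including its connecting time, is at most $1/i$ of the elapsed time. Then
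\[
\frac{t_{j+1}}{t_j}\to1,\qquad\liminf_{j\to\infty}\frac1{t_j}\sum_{i\le j}\log\#S_i\ge\hmax-\kappa .
\]
By \eqref{eq:out}, every $u(\mathbf z)x$ diverges on average.

Push the uniform product measure on $\prod S_j$ forward to $U$ by $\mathbf z\mapsto u(\mathbf z)$. There is $t_*$ such that any two points $u,u'$ of a box of order $t\ge t_j+t_*$ satisfy $u'u^{-1}\in\cB_{t_j}(r_0)$. By \eqref{eq:sep}, such a box has measure at most $\prod_{i\le j}(\#S_i)^{-1}$. A box of order $t$ therefore has measure at most $e^{-(\hmax-\kappa-o(1))t}$. The mass distribution principle gives the lower bound.

If $\vartheta$ is the only positive eigenvalue of $\ad H$, then $U$ is abelian and the boxes of order $t$ are the Euclidean balls of radius $e^{-\vartheta t}$. This proves the last statement.
\end{proof}

\section{Applications and Examples}\label{sec:ex}

If $-1\in W_0$, then $\alpha^*=\alpha$ for all $\alpha$, and Lemma~\ref{lem:p}(b) removes the minimization over $s$ in \eqref{eq:kappa}:
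\[
h_\infty=\ip\rho H+\max_{\alpha\in\Delta}\ \max_{w\in W}\ip{w\rho_{L_\alpha}}H .
\]
Here $\rho_{L_\alpha}=\rho-\chi_\alpha/2$ is the half sum of the positive roots of the Levi subgroup of $P_\alpha$. In real rank one $\rho_{L_\alpha}=0$, and we recover the value $\hmax/2$ of \cite{ekp,kp}.

\subsection{Special linear groups}

\begin{example}[Number fields]
Let $\Gamma$ be $\SL_n$ of the ring of integers of a number field. At each infinite place $\mathsf v$, let $H$ have diagonal entries $\eta^{\mathsf v}_1\ge\dots\ge\eta^{\mathsf v}_n$. Put $e_{\mathsf v}=1$ at real places and $e_{\mathsf v}=2$ at complex places.

By Remark~\ref{rem:first}, $\kappa=\kappa_{\alpha_1}$. For an integer $j\in[0,n]$, sorting the coordinates of $\rho-\frac jn\chi_{\alpha_1}$ gives
\[
-p\big(\tfrac jn\chi_{\alpha_1}\big)=\sum_{\mathsf v}e_{\mathsf v}(\eta^{\mathsf v}_1+\dots+\eta^{\mathsf v}_j),
\]
and $p$ is affine between these points. Hence
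\[
\kappa=\max_{1\le j<n}\ \sum_{\mathsf v}e_{\mathsf v}(\eta^{\mathsf v}_1+\dots+\eta^{\mathsf v}_j).
\]
For $\SL_n(\Z)$ this is the sum of the positive entries of $H$. We do not claim this case as new; see \cite{kklm,dfsu,mo,so}.
\end{example}

\begin{example}[Dependence on the lattice]
In real rank one, $h_\infty$ depends only on $G$ and $H$. This fails in higher rank. Let $\mathbf G$ be $\SL_2$ over an indefinite quaternion division algebra over $\Q$, so that $G=\SL_4(\R)$. There is only one simple rational root, and $\rho_{L_\alpha}=\frac12(1,-1,1,-1)$. Thus $\kappa=\eta_1-\eta_4$. For $H=\operatorname{diag}(3,-1,-1,-1)$ we have $\hmax=12$. The entropy at infinity is $8$ for this lattice and $9$ for $\SL_4(\Z)$.
\end{example}

\subsection{Siegel modular groups and symmetric matrices}
A real $g\times g$ matrix $M$ is \emph{singular on average} \cite{kklm} if the lattice $\left(\begin{smallmatrix}I&M\\0&I\end{smallmatrix}\right)\Z^{2g}$ diverges on average under $\operatorname{diag}(e^tI,e^{-t}I)$. By Dani's correspondence, singular matrices have this property.

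\begin{corollary}
Let $X=\Sp_{2g}(\R)/\Sp_{2g}(\Z)$, and let $H$ have eigenvalues $\pm\eta_1,\dots,\pm\eta_g$ with $\eta_1\ge\dots\ge\eta_g\ge0$. Then
\[
h_\infty=\hmax-(\eta_1+\dots+\eta_g).
\]
The symmetric $g\times g$ matrices that are singular on average form a set of Hausdorff dimension $g^2/2$. In particular, the singular symmetric matrices have dimension at most $g^2/2$.
\end{corollary}

\begin{proof}
In standard coordinates $\rho=(g,\dots,1)$, the group $W$ consists of the signed permutations, and $\chi_{\alpha_k}$ is a multiple of $e_1+\dots+e_k$. For $\Lambda=(g-k+1)(e_1+\dots+e_k)$ we have
\[
\rho-\Lambda=(k-1,\dots,1,0,\ g-k,\dots,1).
\]
For $1\le j\le g$, at most $g-j$ of these entries are $\ge j$. After sorting, the vector is therefore bounded entrywise by $(g-1,\dots,1,0)$. This gives $\kappa_{\alpha_k}\ge\eta_1+\dots+\eta_g$. For $k=1$ we have $\Lambda=\chi_{\alpha_1}/2$, and equality holds by Lemma~\ref{lem:p}(b).

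Now take all $\eta_i=1$. Then $U$ is the group of symmetric matrices, $\vartheta=2$, $\hmax=g(g+1)$ and $\kappa=g$. The map $X\to\SL_{2g}(\R)/\SL_{2g}(\Z)$ is proper, so divergence on average means the same in both spaces. Theorem~\ref{thm:dim} gives the dimension $(g(g+1)-g)/2=g^2/2$.
\end{proof}

\begin{thebibliography}{KKLM}

\bibitem[AGMS]{agms} J.~An, L.~Guan, A.~Marnat and R.~Shi, \emph{Divergent trajectories on products of homogeneous spaces}, Adv. Math. 390 (2021).

\bibitem[Bo]{bo} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem[BT]{bt} A.~Borel and J.~Tits, \emph{Groupes r\'eductifs}, Publ. Math. Inst. Hautes \'Etudes Sci. 27 (1965).

\bibitem[Ch]{ch} Y.~Cheung, \emph{Hausdorff dimension of the set of singular pairs}, Ann. of Math. 173 (2011).

\bibitem[CC]{cc} Y.~Cheung and N.~Chevallier, \emph{Hausdorff dimension of singular vectors}, Duke Math. J. 165 (2016).

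\bibitem[DFSU]{dfsu} T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024).

\bibitem[EK]{ek} M.~Einsiedler and S.~Kadyrov, \emph{Entropy and escape of mass for $\SL_3(\Z)\backslash\SL_3(\R)$}, Israel J. Math. 190 (2012).

\bibitem[EKP]{ekp} M.~Einsiedler, S.~Kadyrov and A.~Pohl, \emph{Escape of mass and entropy for diagonal flows in real rank one situations}, Israel J. Math. 210 (2015).

\bibitem[EL]{el} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10, 2010.

\bibitem[ELMV]{elmv} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012).

\bibitem[EM]{em} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

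\bibitem[EMM]{emm} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[GV]{gv} R.~Gangolli and V.~S.~Varadarajan, \emph{Harmonic analysis of spherical functions on real reductive groups}, Springer, 1988.

\bibitem[GS]{gs} L.~Guan and R.~Shi, \emph{Hausdorff dimension of divergent trajectories on homogeneous spaces}, Compos. Math. 156 (2020).

\bibitem[IJV]{ijv} G.~Iommi, T.~Jordan and A.~Velozo, \emph{Pressure at infinity and large deviations}, arXiv preprint, 2026.

\bibitem[Ka1]{ka1} S.~Kadyrov, \emph{Positive entropy invariant measures on the space of lattices with escape of mass}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem[Ka2]{ka2} S.~Kadyrov, \emph{Entropy and escape of mass for Hilbert modular spaces}, J. Lie Theory 22 (2012).

\bibitem[KKLM]{kklm} S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss and G.~Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017).

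\bibitem[KP]{kp} S.~Kadyrov and A.~Pohl, \emph{Amount of failure of upper-semicontinuity of entropy in non-compact rank-one situations, and Hausdorff dimension}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem[KM]{km} D.~Kleinbock and G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).

\bibitem[Mo]{mo} R.~Mor, \emph{Bounding entropy for one-parameter diagonal flows on $\SL_d(\R)/\SL_d(\Z)$ using linear functionals}, arXiv preprint.

\bibitem[RW]{rw} F.~Rodriguez Hertz and Z.~Wang, \emph{On $\epsilon$-escaping trajectories in homogeneous spaces}, Discrete Contin. Dyn. Syst. 41 (2021).

\bibitem[So]{so} O.~N.~Solan, \emph{Parametric geometry of numbers with general flow}, arXiv preprint, 2021.

\end{thebibliography}

\end{document}
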